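\documentclass[10pt]{amsart}
\usepackage[leqno]{amsmath}
\usepackage{amsthm,amssymb,mathrsfs}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\ms}{\mathscr}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\cY}{\mathscr{Y}}
\newcommand{\cW}{\mathscr{W}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cZ}{\mathscr{Z}}
\newcommand{\ov}{\overline}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Compactification of maps to higher stacks and the \'etale homotopy type at infinity}
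\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a map from a separated Deligne--Mumford stack of finite type over a noetherian base to a higher Artin stack satisfying the valuative criterion of properness extends, in an essentially unique way, to a compactification with finite diagonal. No tameness or regularity is assumed. It follows that the \'etale homotopy type and the flat cohomology of any variety are computed by its stacky compactifications, and that higher Deligne--Mumford stacks can be compactified.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Conrad, Lieblich and Olsson \cite[Thm.~1.2.1]{clo} proved that a separated algebraic space $U$ of finite type over a quasi-compact and quasi-separated base $S$ is open in a proper algebraic space over $S$. One of their main reasons was cohomological: such a compactification computes the cohomology of $U$ with proper supports. They also pointed to stacks as the next case to be understood.

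Ordinary cohomology is not computed by compactifications of this kind, because a class on $U$ may be ramified at infinity. For a regular scheme with a normal crossings boundary, tame ramification is removed by passing to a root stack. This device is used for Brauer classes in \cite{li}, and for maps to proper tame stacks in \cite{bv} and \cite{me}. Its homotopical form is a theorem of Carchedi, Scherotzke, Sibilla and Talpo \cite{csst}: the infinite root stack of a log regular scheme has the \'etale homotopy type of the interior, after completion away from the residue characteristics.

Tame stacks cannot do more. Over an algebraically closed field of characteristic $p$, a normal tame compactification of $\mathbf{A}^1$ has ${\rm H}^1(\ms O)=0$ and hence no nontrivial $\Z/p$-torsor, whereas ${\rm H}^1(\mathbf{A}^1,\Z/p)$ is infinite. Rydh \cite{rytalk} proposed describing wild ramification by wild stacks, and Kobin \cite{ko} has developed Artin--Schreier root stacks for curves. We show that stacks with finite diagonal account for all ramification, in every dimension and every cohomological degree.

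\subsection{Main results}

Let $S$ be a noetherian algebraic space, and let $\cU$ be a separated Deligne--Mumford stack of finite type over $S$. A {\em compactification} of $\cU$ is a schematically dense open immersion $\cU\hookrightarrow\ov{\cU}$ into an algebraic stack that is proper with finite diagonal over $S$.

We call a higher Artin stack $\cM$, locally of finite presentation over $S$, {\em valuatively proper} if $\cM(V)\to\cM(K)$ is an equivalence of spaces for every valuation ring $V$ over $S$ whose fraction field $K$ is algebraically closed.

\begin{theorem}\label{main}
The compactifications of $\cU$ form a non-empty cofiltered category. For every valuatively proper higher Artin stack $\cM$ over $S$, restriction is an equivalence of spaces
$$\varinjlim_{\ov{\cU}}\ \Map_S(\ov{\cU},\cM)\ \xrightarrow{\ \sim\ }\ \Map_S(\cU,\cM).$$
\end{theorem}

If $\cU$ is an algebraic space and $\cM$ is a proper $1$-stack with finite diagonal, a map is extended by applying Zariski's Main Theorem to its graph. That argument is not available for a target such as the Eilenberg--MacLane stack $K(G,n)$. Targets of this kind give the following consequences, which are of interest already for smooth affine varieties.

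\begin{corollary}\label{homotopy}
Let $\cU$ and $S$ be as above.
\begin{enumerate}
\item The map from the \'etale homotopy type of $\cU$ to the inverse limit of the \'etale homotopy types of its compactifications is an equivalence on all Postnikov truncations.
\item If $G$ is a proper flat commutative group scheme over $S$, for instance a finite flat one, then $\varinjlim {\rm H}^i_{\rm fppf}(\ov{\cU},G)\simeq{\rm H}^i_{\rm fppf}(\cU,G)$ for all $i$.
\item Every torsion class in ${\rm H}^2(\cU,\mathbf{G}_m)$, of any order, extends to a compactification.
\end{enumerate}
\end{corollary}

We also obtain a specialization theorem with no hypothesis of good reduction and no restriction on the coefficients. Over a discrete valuation ring, with $\cU$ a proper variety over the fraction field, the limit in it runs over the proper flat models with finite diagonal.

\begin{corollary}\label{special}
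Suppose $S$ is the spectrum of a henselian noetherian local ring, with closed point $s$. Then ${\rm H}^i(\cU,\Z/n)\simeq\varinjlim{\rm H}^i(\ov{\cU}_s,\Z/n)$ for all $i$ and all $n\ge1$.
\end{corollary}

Finally, we extend Nagata's theorem to higher stacks. By a {\em separated higher Deligne--Mumford stack of finite type} over $S$ we mean a truncated \'etale sheaf of spaces $\cZ$ on $S$-schemes such that $\tau_{\le1}\cZ$ is a separated Deligne--Mumford stack of finite type over $S$, and the homotopy sheaves $\pi_i$ for $i\ge2$ are finite \'etale at every base point.

\begin{theorem}\label{higher}
Let $S$ be a quasi-compact and quasi-separated algebraic space. Every separated higher Deligne--Mumford stack $\cZ$ of finite type over $S$ is open in a higher Artin stack $\ov{\cZ}$ such that $\tau_{\le1}\ov{\cZ}$ is proper with finite diagonal over $S$ and the homotopy sheaves of $\ov{\cZ}$ in degrees $\ge2$ are finite \'etale.
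\end{theorem}

For algebraic spaces, the existence of a compactification is the theorem of \cite{clo}, which we use. For $1$-stacks in characteristic zero, and under a tameness condition in general, it is due to Rydh \cite{rytame}. Our compactifications may have non-reduced stabilizers at boundary points of positive characteristic. We do not claim that they can be taken to be Deligne--Mumford there, nor that they are smooth when $\cU$ is.

Here is the plan. Theorem \ref{main} is proved in \S\ref{noeth} by comparing two sheaves on the limit of all blow-ups of a fixed compactification of the coarse space. This limit is set up in \S\ref{models}. The main task is to produce a {\em global} compactification whose stabilizer at a given point of the limit sees a given piece of the local Galois group. In \S\ref{root} we attach a proper stack to a monic polynomial and a Cartier divisor. It alters nothing away from the divisor, even where the polynomial has multiple roots. This allows us, in \S\ref{localize}, to transplant it from an \'etale neighborhood to the whole space. In \S\ref{exist} we construct a first compactification of $\cU$, and in \S\ref{concl} we compute stalks. The other results are deduced in \S\ref{apps}. The appendix contains the facts about valuations that we need.

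Several ingredients are borrowed. The use of limits of blow-ups and the description of their local rings follow Fujiwara--Kato \cite{fk} and Temkin \cite{te}. The quotient of a frame bundle in \S\ref{root} is an instance of the relative coarse space of \cite[\S3]{aov}. The strategy of \S\ref{exist}, which is to make transition covers \'etale by a stacky modification and then glue, is that of \cite{rytame}, although we use no result from that draft.

\subsection{Terminology and conventions}\label{conv}

``Dense'' means schematically dense, and closures are scheme-theoretic. A {\em higher Artin stack} is a truncated \'etale sheaf of spaces on ordinary schemes that is geometric in the sense of \cite{tv}. If it is locally of finite presentation then it commutes with filtered direct limits of rings. We use that filtered colimits of $n$-truncated spaces commute with totalizations, and in particular with homotopy fixed points $(\cdot)^{hG}$ for finite groups $G$.

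We rely on the following results, besides the standard limit arguments of \cite[App.~B]{ryapp}.

\begin{itemize}
\item[(F)] {\em Flattening} \cite[I, 5.7.9]{rg}. Let $W\to X$ be a finite type map of noetherian algebraic spaces that is flat over an open $U\subseteq X$. There is a blow-up of $X$ with center disjoint from $U$ over which the strict transform of $W$ is flat.
\item[(R1)] {\em Finite covers} \cite[Thm.~B]{ryapp}. A quasi-compact algebraic stack with quasi-finite separated diagonal admits a finite surjection from a scheme.
\item[(R2)] {\em Approximation} \cite[Thms.~C, D]{ryapp}. Such a stack $\cY$, over a quasi-compact and quasi-separated algebraic space $X$, is an inverse limit of finitely presented $X$-stacks along affine maps. These maps may be taken to be closed immersions if $\cY$ is of finite type. In any such inverse system, if the limit is affine, or separated, or has affine or unramified diagonal over $X$, then the same holds at all sufficiently late stages.
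\end{itemize}

A proper algebraic stack with finite diagonal is valuatively proper. Indeed, full faithfulness holds because its $\Isom$-schemes are finite, and essential surjectivity follows from (R1).

\section{The extension theorem}\label{noeth}

\subsection{Models and neighborhoods}\label{models}

The coarse space $U$ of $\cU$ is separated and of finite type over $S$, and $\cU\to U$ is a proper universal homeomorphism \cite{km}. By \cite[Thm.~1.2.1]{clo} and a blow-up, we can write $U=X-D$ with $X$ a proper algebraic space over $S$ and $D$ an effective Cartier divisor. From now on a {\em blow-up} $X'\to X$ has center disjoint from $U$. Blow-ups form a cofiltered system that is stable under composition, and $D$ pulls back to a Cartier divisor on each of them.

A {\em model} of $\cU$ is a proper map $\cX\to X$ with finite diagonal, together with an isomorphism $\cX\times_XU\simeq\cU$ under which $\cU$ is dense in $\cX$. We shall also use models of the algebraic space $U$.

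A morphism of compactifications, or of models, is required to extend the identity of $\cU$. By density there is at most one compatible $2$-isomorphism between two morphisms, so we obtain ordinary categories. Two objects are dominated by their {\em join}, the relative spectrum over their product of the subalgebra described as follows: $\cU$ is finite over $\cU\times\cU$, so by Zariski's Main Theorem \cite[Thm.~16.5]{lmb} its algebra of functions extends to a coherent subalgebra of the direct image of $\ms O_{\cU}$, and we choose one such extension. (Products are over $S$ for compactifications and over $X$ for models.) Two parallel morphisms $f,g$ are equalized on the closure of $\cU$ in the finite cover $\Isom(f,g)$. Thus both categories are cofiltered if they are non-empty.

Models form a full subcategory of compactifications, as $X$ is separated over $S$. Any $\ov{\cU}$ is dominated by the closure of $\cU$ in $\ov{\cU}\times_SX$, which is a model because $\cU\to U$ is proper. {\em It therefore suffices to prove Theorem \ref{main} with models in place of compactifications.} Likewise, the models that factor through a given blow-up $X'$ are cofinal, and the factorization is unique.

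Let $\cY$ be a noetherian stack over $X$ in which $j:\cY\times_XU\to\cY$ is dense. A {\em finite modification} of $\cY$ is the relative spectrum of a coherent subalgebra of $j_*\ms O$. The limit of the finite modifications is the normalization $\cY^\nu$ of $\cY$ in $\cY\times_XU$. Normalization commutes with \'etale base change, so we have:

\begin{itemize}
\item[(N)] If $\cY'\to\cY$ is representable, \'etale and finitely presented, then each finite modification of $\cY'$ is dominated by the pullback of a finite modification of $\cY$.
\end{itemize}

Let $\ms C$ be the direct limit, over all blow-ups $X'$, of the categories of finitely presented \'etale $X'$-spaces. We take finite jointly surjective families as covers. The topos of $\ms C$ is the inverse limit of the \'etale topoi of the $X'$. It is coherent, so it has enough points by Deligne's theorem \cite[VI, \S8, 9.0]{sga4}. A {\em point} $\xi$ is a compatible system of geometric points $\xi_{X'}$ of the $X'$. A {\em neighborhood} of $\xi$ is an affine scheme $Y$, \'etale over some $X'$, with a lift of $\xi_{X'}$. We use two consequences.

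\begin{itemize}
\item[(C1)] Let $Y_0\in\ms C$. For every point $\xi$ and every lift of $\xi$ to $Y_0$, choose a neighborhood mapping compatibly to $Y_0$. Then finitely many of these cover $Y_0$, after pullback to a common blow-up.
\item[(C2)] A map of truncated sheaves of spaces on $\ms C$ is an equivalence if it is one on every stalk.
\end{itemize}

For $Y$ \'etale over $X'$ and a model $\cX$ over $X'$, we write $\cX_Y=\cX\times_{X'}Y$ and $\cU_Y=\cU\times_{X'}Y$.

Fix a point $\xi$, and let $\pi$ be a local equation of $D$ at $\xi$. Put
$$O=\varinjlim_Y\Gamma(Y,\ms O_Y),\qquad A=O[1/\pi],\qquad \cU_A=\cU\times_U\Spec A=\varprojlim_Y\cU_Y,$$
where $Y$ runs over the neighborhoods of $\xi$. By Lemma \ref{localring}, $A$ is a henselian local ring, and $O$ is the preimage in $A$ of a henselian valuation ring $V$ of the residue field $K$. In particular $O$ is integrally closed in $A$.

\'Etale-locally on $U$, the stack $\cU$ is the quotient of a finite scheme by a finite group \cite[Lemma~2.2.3]{av}. Since $A$ is henselian, the connected stack $\cU_A$ therefore has a finite \'etale cover by a finite $A$-scheme. Let $\Spec B_G\to\cU_A$ run through the pointed connected Galois covers that are finite $A$-schemes, with $G$ denoting the Galois group. Let $B_G^+$ be the integral closure of $O$ in $B_G$, and put
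$$B=\varinjlim B_G,\qquad B^+=\varinjlim B_G^+.$$
Each $B_G$ is henselian local, and $B$ is strictly henselian. By Lemma \ref{localring}, $B^+$ is the preimage in $B$ of a valuation ring of the residue field of $B$.

\subsection{A wild root construction}\label{root}

\begin{proposition}\label{gadget}
Let $Y$ be a noetherian algebraic space, $T$ an effective Cartier divisor on $Y$ with local equation $t$, and $L$ a line bundle. Let $f=z^n+a_1z^{n-1}+\dots+a_n$ with $a_i\in\Gamma(Y,L^i)$, and let $\Delta$ be its discriminant. There is a proper map $\cG(f,T)\to Y$ with finite diagonal having the following properties.
\begin{enumerate}
\item It is an isomorphism over $Y-T$, and $Y-T$ is dense in $\cG(f,T)$.
\item If $T$ pulls back to a Cartier divisor $T'$ on a noetherian $Y$-space $Y'$, then $\cG(f,T')$ is the closure of $Y'-T'$ in $\cG(f,T)\times_YY'$.
\item If $\Delta$ divides $t$ locally on $Y$, then the $\mathfrak S_n$-torsor of ordered roots of $f$ over $Y-T$ extends to an $\mathfrak S_n$-torsor over $\cG(f,T)$.
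\end{enumerate}
\end{proposition}

Nothing is assumed about $\Delta$ in (1). This is what will let us glue.

\begin{proof}
{\bf Step 1 (the universal case).} Let $R=\Z[a_1,\dots,a_n,t]$, viewed as the ring of $\mathfrak S_n$-invariants in $R'=\Z[z_1,\dots,z_n,t]$. Let $M=(z_i^{j-1})_{i,j}$ be the Vandermonde matrix, so $(\det M)^2=\Delta$. Let $P$ be the quasi-affine $R'$-scheme of pairs of $n\times n$ matrices $(\alpha,\beta)$ such that
$$M\alpha=t\beta,\qquad {\rm rank}\begin{pmatrix}\alpha\\ \beta\end{pmatrix}=n.$$
The group $\GL_n$ acts by right multiplication on $\alpha$ and $\beta$. This makes $P$ a $\GL_n$-torsor over a closed subscheme $N$ of the Grassmannian ${\rm Gr}(n,2n)_{R'}$, and $N$ is proper over $R$. The group $\mathfrak S_n$ acts on $P$ by permuting the $z_i$ and the rows of $\beta$, leaving $\alpha$ fixed. The two actions commute.

Let $Q=P/\mathfrak S_n$ be the quotient {\em scheme}. It is separated and of finite type over $R$, and $P\to Q$ is finite and surjective. Quotients by finite groups commute with flat base change, so $\GL_n$ acts on $Q$. Put
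$$\cG^{\rm u}=[Q/\GL_n].$$

The action map $Q\times\GL_n\to Q\times_RQ$ is affine and of finite type. It is universally closed, because the corresponding map for $P$ is a closed immersion and $P\to Q$ is finite and surjective. Hence it is finite, so $\cG^{\rm u}$ has finite diagonal over $R$. As $N\to\cG^{\rm u}$ is surjective, $\cG^{\rm u}$ is proper over $R$.

Where $t$ is invertible we have $\beta=t^{-1}M\alpha$, and the rank condition says that $\alpha$ is invertible. So there $P=\Spec R'[1/t]\times\GL_n$, with $\mathfrak S_n$ acting only on the first factor. It follows that $\cG^{\rm u}\to\Spec R$ is an isomorphism over $\{t\ne0\}$.

The open subscheme $P^\circ=\{\det\beta\ne0\}$ is stable under both groups, so it defines open substacks $N^\circ\subseteq N$ and $\cG^\circ\subseteq\cG^{\rm u}$. The rows of an invertible matrix are distinct, so $\mathfrak S_n$ acts freely on $P^\circ$. Thus $N^\circ\to\cG^\circ$ is an $\mathfrak S_n$-torsor. Over $\{t\Delta\neq0\}$ it is the torsor of ordered roots.

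{\bf Step 2 (pullback).} Let $\mathbf G_m^2$ act on $P$ by
$$(\lambda,\mu)\cdot(z,t,\alpha,\beta)=\bigl(\lambda z,\ \mu t,\ \mu\,{\rm diag}(1,\lambda^{-1},\dots,\lambda^{1-n})\,\alpha,\ \beta\bigr).$$
This commutes with the other two actions and preserves $P^\circ$. So everything in Step 1 descends to $[\Spec R/\mathbf G_m^2]$. The data $(L,f,T)$ define a map from $Y$ to this stack. Let $\cG(f,T)$ be the closure of $Y-T$ in the pullback of $\cG^{\rm u}$. Properties (1) and (2) are clear.

For (3) we show that $\cG(f,T)$ maps into $\cG^\circ$. Every point of $\cG(f,T)$ is the image of the closed point of a valuation ring, with algebraically closed fraction field, whose generic point maps into $Y-T$. After trivializing the line bundles, the resulting point of $\cG^{\rm u}$ lifts to the finite cover $N$ and then to $P$. In the valuation ring $t\ne0$ and $\det M$ divides $t$, so $tM^{-1}$ has integral entries. Now
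$$\begin{pmatrix}\alpha\\ \beta\end{pmatrix}=\begin{pmatrix}tM^{-1}\\ 1\end{pmatrix}\beta$$
has rank $n$ at the closed point, so $\beta$ is invertible.
\end{proof}

\subsection{Prescribing inertia at infinity}\label{localize}

\begin{proposition}\label{inertia}
Let $\xi$ be a point and $A'$ a finite \'etale $A$-algebra. There are a neighborhood $Y\to X'$ of $\xi$, a model $\cW$ of $U$ over $X'$, and a finite \'etale surjection $\ms Q\to\cW_Y$ whose pullback to $\Spec A$ splits $A'$.
\end{proposition}

\begin{proof}
If $\xi$ lies over $U$ then $A$ is strictly henselian and there is nothing to prove. So assume that $\xi$ lies over $D$.

{\bf Step 1 (a polynomial).} Let $u\in U$ be the image of the closed point of $\Spec A$. By \cite[II, 6.4]{kn} there are an affine scheme $W$, \'etale over $U$, and a point $w\in W$ over $u$ with trivial residue field extension. As $A$ is henselian, $\Spec A\to U$ lifts to a map to $W$ sending the closed point to $w$. The extension $K/k(w)$ is separable algebraic, because $\Spec A$ is a limit of \'etale $U$-schemes. Hence there is a separable monic polynomial over $k(w)$, say of degree $n$, whose splitting field over $K$ splits $A'\otimes_AK$.

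After shrinking $W$, this polynomial lifts to a monic $f\in\ms O(W)[z]$ with invertible discriminant, and $w$ is the only point of $W$ over $u$. The torsor of ordered roots of $f$ over $A$ splits $A'$.

By Zariski's Main Theorem, $W$ is a dense open subspace of a finite $X$-space $\ov W$. Let $\ms K$ be a coherent ideal on $\ov W$ with zero set $\ov W-W$. Choose $c\ge0$ such that multiplication by each coefficient of $f$ carries $\ms K^c$ into $\ms O_{\ov W}$. Since $O$ is integrally closed in $A$, the map $\Spec A\to W$ extends to an $X$-map $\Spec O\to\ov W$. Both $\ms K$ and ${\rm disc}(f)$ generate the unit ideal of $A$. So we can choose $a,e\ge0$ with
\begin{equation}\label{bounds}
\pi^a\in\ms KO,\qquad \pi^e\in{\rm disc}(f)\cdot(\ms KO)^{cn(n-1)}.
\end{equation}
Put $b=a+e$.

{\bf Step 2 (an \'etale neighborhood of a deep divisor).} Let $\ms I$ be the ideal of $D$. Blow up $\ov W$ along $\ms K+\ms I^b$, and let $\ms E$ be the resulting invertible ideal. The ideals $\ms K\ms E^{-1}$ and $\ms I^b\ms E^{-1}$ have disjoint zero loci. Let $W_1$ be the complement of the first locus, and let $T_1\subseteq W_1$ be the closed subspace defined by the second ideal. Then $W_1\times_XU=W$ and $\ms K\ms O_{W_1}=\ms E$. Moreover $T_1$ lies over $D$ and is {\em proper} over $X$.

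By (F) there is a blow-up $X_2\to X$ such that the strict transform $W_2\subseteq W_1\times_XX_2$ is flat over $X_2$. Let $Z\subseteq X_2$ be the reduced closure of $u$. The map $W_2\times_{X_2}Z\to Z$ is flat, separated, and generically an isomorphism. By Lemma \ref{flatmono} it is an open immersion. In particular, the flat map $W_2\to X_2$ is \'etale at all points over $Z$.

Let $C$ be the preimage of $T_1$ in $W_2\times_{X_2}Z$. The map $C\to X_2$ is a proper monomorphism, hence a closed immersion, and $W_2\times_{X_2}C=C$. Let $X_3\to X_2$ be the blow-up along $C$, with exceptional divisor $T$. Let $W_3$ be the pullback to $X_3$ of the \'etale locus of $W_2\to X_2$. Then $T$ lies over $D$, and $W_3\to X_3$ is \'etale and an isomorphism over $T$.

We claim that $\Spec A\to W$ extends to an $X_3$-map $\Spec O\to W_3$. The ideal $(\ms K+\ms I^b)O=\ms KO$ is invertible by Lemma \ref{localring}, so $\Spec O\to\ov W$ lifts to $W_1$. The induced map to $W_1\times_XX_2$ factors through $W_2$, since $\pi$ is not a zero divisor in $O$. It lands in the \'etale locus, since $\Spec V$ maps into $Z$. This proves the claim.

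The ideal of $T$ in $O$ is the sum of the ideals of $Z$ and of $T_1$. The first lies in $\mathfrak m_A=\bigcap_m\pi^mO$. The second is $\pi^b(\ms KO)^{-1}$, which lies in $\pi^eO$. Thus
\begin{equation}\label{deep}
\text{the equation of $T$ is divisible by $\pi^e$ in $O$.}
\end{equation}

{\bf Step 3 (gluing).} On $W_3$ the coefficients of $f$ are sections of the powers of $L=\ms E^{-c}$. So we can form $\cG(f,T)\to W_3$. It is an isomorphism away from $T$, and $W_3\times_{X_3}W_3$ is the union of two open subspaces, namely the diagonal and the part over $X_3-T$. Hence $\cG(f,T)$ and $X_3-T$ glue along the \'etale cover $\{W_3,\,X_3-T\}$ of $X_3$. The result is proper with finite diagonal over $X_3$, since this can be checked on the cover. It is therefore a model $\cW_3$ of $U$.

By \eqref{bounds} and \eqref{deep}, the discriminant of $f$, as a section of $L^{n(n-1)}$, divides the equation of $T$ in $O$. So $\Spec O\to W_3$ factors through a neighborhood $Y\to X'$ of $\xi$ on which the same divisibility holds. Let $\cW$ be the closure of $U$ in $\cW_3\times_{X_3}X'$. By Proposition \ref{gadget}(2) and (3), the torsor of ordered roots of $f$ extends over $\cW_Y$. This extension is the required $\ms Q$.
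\end{proof}

\subsection{Existence of a model}\label{exist}

\begin{proposition}\label{model}
There are a blow-up $X'$, a model $\cX$ of $\cU$ over $X'$, and an \'etale cover $\{Y_i\to X'\}$ such that each $\cX_{Y_i}$ has a finite \'etale cover whose restriction over $U$ is a finite $(Y_i\times_XU)$-scheme.
\end{proposition}

\begin{proof}
{\bf Step 1 (charts).} For each point $\xi$, a cover $\Spec B_G\to\cU_A$ spreads out to a $G$-torsor over $\cU_Y$ for some neighborhood $Y$. By (R2) we may assume that its total space is affine. Being proper over $Y\times_XU$, it is then finite. By (C1) we obtain a blow-up $X'$, a finite \'etale covering family $\{Y_i\to X'\}$ (finite in number), and $G_i$-torsors $Z_i\to\cU_{Y_i}$ with $Z_i$ finite over $Y_i\times_XU$.

Put $Y_{ij}=Y_i\times_{X'}Y_j$ and $Z_{ij}=Z_i\times_{\cU}Z_j$. Then $Z_{ij}$ is a $G_j$-torsor over $Z_i\times_{Y_i}Y_{ij}$. For a model $\cW$ of $U$ over $X'$, let $\ms N_i$ be the normalization of $\cW_{Y_i}$ in $Z_i$, and let $\ms N_{ij}$ be the normalization of $\cW_{Y_{ij}}$ in $Z_{ij}$.

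{\bf Step 2 (making the overlaps \'etale).} We claim that $\cW$ can be chosen so that every map
\begin{equation}\label{overlap}
\ms N_{ij}\longrightarrow\ms N_i\times_{Y_i}Y_{ij}
\end{equation}
is a $G_j$-torsor.

Take a point $\xi$ with a lift to $Y_{ij}$. The pullback of $Z_i$ to the strict henselization of $A$ is a finite disjoint union of strictly henselian local schemes, so the torsor $Z_{ij}$ is trivial on it. This torsor is therefore trivialized by a finite \'etale extension $A'$ of $A$. Apply Proposition \ref{inertia} to $A'$, obtaining a model $\cW^\xi$ and a cover $\ms Q\to\cW^\xi_Y$. After shrinking $Y$, it maps to $Y_{ij}$, and our torsor becomes trivial after base change to $\ms Q\times_XU$.

Suppose $\cW$ dominates $\cW^\xi$. The pullback of $\ms Q$ is \'etale over $\cW_{Y_{ij}}$. Normalization commutes with \'etale base change and with disjoint unions, so \eqref{overlap} becomes a trivial torsor over this pullback. Hence \eqref{overlap} is a torsor over $\cW_Y$. By (C1), finitely many such $Y$ cover each $Y_{ij}$. Any $\cW$ dominating the corresponding finitely many $\cW^\xi$ has the claimed property.

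{\bf Step 3 (gluing).} Let $\cY_i=[\ms N_i/G_i]$. This stack is quasi-compact and universally closed over $Y_i$, has finite diagonal over $Y_i$, and restricts to $\cU_{Y_i}$ over $U$. By Step 2, the stack $[\ms N_{ij}/G_i\times G_j]$ maps isomorphically to the restrictions of both $\cY_i$ and $\cY_j$ to $Y_{ij}$.

The structure sheaf of $\cY_i$ is an integrally closed subsheaf of the direct image of that of $\cU_{Y_i}$. As the diagonals are finite, a $2$-isomorphism over $U$ between maps of these stacks extends uniquely. So the cocycle data and their compatibilities extend from $\cU$, and the $\cY_i$ glue. We get a quasi-compact algebraic stack $\cY$, universally closed with finite diagonal over $X'$, in which $\cY\times_XU=\cU$ is dense. It need not be of finite type.

{\bf Step 4 (approximation).} By (R2) there is an affine map $\cY\to\cY_0$, where $\cY_0$ is separated and of finite type over $X'$ with affine, hence finite, diagonal. Replace $\cY_0$ by the schematic image of $\cY$. Then $\cY\to\cY_0$ is affine, universally closed and dominant, so it is integral and surjective. In particular $\cY_0$ is proper over $X'$.

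Write $\cY=\varprojlim\cY_\lambda$, where the $\cY_\lambda$ are the spectra of the coherent $\ms O_{\cY_0}$-subalgebras of $\ms O_{\cY}$. Since $\cU$ is of finite type, $\cY_\lambda$ is a model of $\cU$ for large $\lambda$. The torsors $\ms N_i\to\cY_i$ descend to some such $\cY_\lambda$, which we take as $\cX$.
\end{proof}

\begin{corollary}\label{torsors}
Let $\xi$ be a point and $G$ a finite group. Every $G$-torsor over $\cU_A$ is the pullback of a $G$-torsor over $\cX_Y$, for some model $\cX$ of $\cU$ and some neighborhood $Y$ of $\xi$.
\end{corollary}

\begin{proof}
The cover in Proposition \ref{model} pulls back to a cover of $\cU_A$ by a finite $A$-scheme $Z$. As in Step 2 above, the given torsor becomes trivial on $Z\otimes_AA'$ for some finite \'etale extension $A'$ of $A$. Take the closure of $\cU$ in the product over $X$ of the model from Proposition \ref{model} and the model of $U$ that Proposition \ref{inertia} provides for $A'$. Call it $\cX$.

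For a small neighborhood $Y$, the torsor spreads out to a torsor $E$ over $\cU_Y$, and there is a finite \'etale surjection $\ms Q\to\cX_Y$ such that $E$ is trivial on $\ms Q\times_XU$. The normalization of $\cX_Y$ in $E$ is then a $G$-torsor over $\cX_Y^\nu$, as we see after pullback to $\ms Q$. It descends to a finite modification of $\cX_Y$, and we conclude by (N).
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{main}}\label{concl}

By Proposition \ref{model} and \S\ref{models}, the category of compactifications is non-empty and cofiltered. For a stack $\cY$ over $X$ write $F(\cY)=\Map_S(\cY,\cM)$.

\begin{lemma}\label{stalk}
For every point $\xi$, the restriction map $\varinjlim_{\cX,Y}F(\cX_Y)\to\varinjlim_YF(\cU_Y)$ is equivalent to the natural map
\begin{equation}\label{stalkmap}
\varinjlim_GF(B_G^+)^{hG}\longrightarrow\varinjlim_GF(B_G)^{hG}.
\end{equation}
\end{lemma}

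\begin{proof}
Let $\mathfrak A$ be the $(2,1)$-category of algebraic stacks of finite type with finite diagonal over $X$. For $\cY\in\mathfrak A$, let $h(\cY)$ be the full subgroupoid of $\Hom_X(\cU_A,\cY)$ formed by the maps whose restriction to $\Spec B$ extends to an $X$-map $\Spec B^+\to\cY$.

Fix a neighborhood $Y_0=\Spec R_0$ of $\xi$. We show that the following two pro-objects of $\mathfrak A$ both corepresent $h$, by restriction to $\cU_A$:
\begin{enumerate}
\item[(a)] the stacks $[\Spec R/G]$, where $R\subseteq B_G^+$ is a finitely generated $G$-stable $R_0$-subalgebra;
\item[(b)] the stacks $\cX_Y$.
\end{enumerate}

For (a), the corepresented functor is $\cY\mapsto\varinjlim_G\cY(B_G^+)^{hG}$. The functor $\cY(B_G^+)\to\cY(B_G)$ is fully faithful, because $\cY$ has finite diagonal and $B_G^+$ is integrally closed in $B_G$. We also have $\cY(B_G)^{hG}=\Hom_X(\cU_A,\cY)$ and $\cY(B^+)=\varinjlim\cY(B_G^+)$. This proves the assertion for (a).

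For (b), consider
$$\rho:\varinjlim_{\cX,Y}\Hom_X(\cX_Y,\cY)\longrightarrow\varinjlim_Y\Hom_X(\cU_Y,\cY)=\Hom_X(\cU_A,\cY).$$
This functor is faithful by density. An isomorphism over $\cU_Y$ between two maps from $\cX_Y$ is a section of a finite morphism, so it extends over a finite modification of $\cX_Y$. By (N), $\rho$ is therefore full. If $\cX$ is a model over $X'$, then Lemma \ref{valuative} applied to $\cX\times_{X'}\Spec B^+$ shows that $\Spec B\to\cX_Y$ extends to $\Spec B^+$. So the image of $\rho$ lies in $h(\cY)$.

By (a), it remains to see that each map $\cU_A\to[\Spec R/G]$ is in the essential image of $\rho$. By Corollary \ref{torsors}, the torsor $\Spec B_G$ comes from a $G$-torsor $E\to\cX_Y$. As $Y$ shrinks, the rings $\Gamma(E\times_XU,\ms O)$ have direct limit $B_G$. Now $R$ is finitely presented over $R_0$, and its generators are integral over $O$. So for small $Y$ the inclusion $R\to B_G$ lifts to an equivariant $R_0$-algebra map $R\to\Gamma(E\times_XU,\ms O)$ whose image is integral over $\Gamma(Y,\ms O)$. By (N), after a finite modification of $\cX$ the image lies in $\Gamma(E,\ms O)$. This gives the desired map $\cX_Y=[E/G]\to[\Spec R/G]$.

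By the Yoneda lemma, the pro-objects (a) and (b) are isomorphic, compatibly with the maps from the pro-object $(\cU_Y)_Y$. The latter corepresents $\Hom_X(\cU_A,\cdot)$, as does the analogue of (a) with $B_G$ in place of $B_G^+$. Applying $F$, which is truncated and commutes with filtered direct limits of rings, proves the lemma.
\end{proof}

The map \eqref{stalkmap} is an equivalence. Indeed, after exchanging the filtered colimit with the totalization that computes homotopy fixed points, it is given in cosimplicial degree $k$ by
$$\varinjlim_G\Map(G^k,F(B^+))\longrightarrow\varinjlim_G\Map(G^k,F(B)),$$
and $F(B^+)\simeq F(B)$ by Lemma \ref{valuative}.

Now define presheaves on $\ms C$ by
$$F^+(Y)=\varinjlim_{\cX}F(\cX_Y),\qquad F^\circ(Y)=F(\cU_Y),$$
where $\cX$ runs over the models lying over a blow-up on which $Y$ is defined. Both are truncated sheaves. For $F^+$ this uses that covers are finite families and that the colimit is filtered. We have just shown that $F^+\to F^\circ$ is an equivalence on every stalk. By (C2) it is an equivalence. Evaluating at $Y=X$ gives Theorem \ref{main}. \qed

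\section{Applications}\label{apps}

\subsection{Homotopy type and cohomology}

\begin{proof}[Proof of Corollary \ref{homotopy}]
For a truncated space $\Sigma$, the constant sheaf $\underline\Sigma$ is a higher Artin stack, \'etale over $S$. Its value on a strictly henselian local ring is $\Sigma$. A valuation ring with algebraically closed fraction field is strictly henselian, so $\underline\Sigma$ is valuatively proper. The \'etale homotopy type of a stack $\cY$ corepresents $\Sigma\mapsto\Map(\cY,\underline\Sigma)$ \cite[Thm.~2.40]{ca}. Thus (1) is Theorem \ref{main} for the targets $\underline\Sigma$.

For (2), the fppf sheaf $K(G,i)$ is a higher Artin stack locally of finite presentation, since flat atlases may be replaced by smooth ones \cite{to}. Let $V$ be a valuation ring with algebraically closed fraction field $K$. Every fppf cover of $\Spec V$ is refined by a finite flat one, and so has a section. Hence the higher flat cohomology of $G$ vanishes over both $V$ and $K$. Also $G(V)=G(K)$. So $K(G,i)$ is valuatively proper, and (2) follows by taking $\pi_0$ in Theorem \ref{main}.

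Finally, (3) follows from (2) with $G=\mu_n$ and the Kummer sequence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{special}]
By Corollary \ref{homotopy} it suffices to show that ${\rm H}^i(\ov{\cU},\Z/n)\to{\rm H}^i(\ov{\cU}_s,\Z/n)$ is bijective for each $\ov{\cU}$. Choose a finite surjection from a scheme onto $\ov{\cU}$, by (R1). Its \v{C}ech nerve consists of proper $S$-schemes. The claim follows from cohomological descent for finite surjections and the proper base change theorem for these schemes \cite[XII]{sga4}.
\end{proof}

\subsection{Proof of Theorem \ref{higher}}

Put $\cU=\tau_{\le1}\cZ$. Call a space {\em $\pi$-finite} if it is truncated and has finitely many components and finite homotopy groups. Such a space has a CW model with finite skeleta.

{\bf Step 1 (a classifying map).} We claim that for any scheme $T$ over $\cU$, the sheaf $\cZ_T=\cZ\times_{\cU}T$ is \'etale-locally the constant sheaf on a simply connected $\pi$-finite space. We argue along the Postnikov tower. Working locally, suppose that $\tau_{\le i-1}\cZ_T$ is constant with value $\Sigma$, and that the $i$th homotopy sheaf is constant with value a finite abelian group $\Gamma$. The next stage is classified by an element of ${\rm H}^{i+1}(\underline\Sigma\times T,\Gamma)$. Since $\Sigma$ has finite skeleta, the sheafification of this group in $T$ is the constant sheaf ${\rm H}^{i+1}(\Sigma,\Gamma)$. So $\tau_{\le i}\cZ_T$ is locally constant, which proves the claim.

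For $\pi$-finite $\Sigma$, the sheaf of automorphisms of $\underline\Sigma$ is the constant sheaf on the truncated space $\Aut(\Sigma)$, again because the skeleta are finite. As $\cU$ is quasi-compact, only finitely many homotopy types $\Sigma_1,\dots,\Sigma_r$ occur as fibers. Therefore $\cZ$ is the pullback of the universal family along a map
$$\varphi:\cU\longrightarrow\underline\Theta,\qquad\Theta=\coprod_j{\rm B}\Aut(\Sigma_j).$$
It suffices to extend $\varphi$ to a stack $\ov{\cU}$, proper with finite diagonal over $S$, that contains $\cU$ as an open substack. We can then take $\ov{\cZ}$ to be the pullback of the universal family. For noetherian $S$ the extension is given by Theorem \ref{main}.

{\bf Step 2 (general base).} By (R2), $\cU$ is an inverse limit, along closed immersions, of separated Deligne--Mumford stacks of finite presentation over $S$. Since $\underline\Theta$ is truncated and locally of finite presentation, $\varphi$ extends to one of these, say $\cU'$.

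By \cite[Thm.~1.2.2]{clo}, $S$ is an inverse limit along affine maps of algebraic spaces $S_\lambda$ of finite presentation over $\Z$. For large $\lambda$, the stack $\cU'$ and its map to $\underline\Theta$ descend to a separated Deligne--Mumford stack of finite type over $S_\lambda$. Apply Theorem \ref{main} over $S_\lambda$, base change the resulting compactification to $S$, and let $\ov{\cU}$ be the closure of $\cU$ in it. \qed

\appendix

\section{Some facts about valuations}

\subsection{Local rings of the limit of blow-ups}

The results of this subsection are variants of known ones; compare \cite{fk} and \cite{te}.

\begin{lemma}\label{flatmono}
A flat separated map of finite type $W\to Z$ between noetherian algebraic spaces that is an isomorphism over a dense open subspace is an open immersion.
\end{lemma}

\begin{proof}
By flatness, the preimage of the dense open subspace is dense in $W\times_ZW$. The diagonal is a closed subspace containing this preimage, so it is everything. A flat monomorphism of finite presentation is an open immersion.
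\end{proof}

\begin{lemma}\label{localring}
Let $\xi$, $O$, $\pi$ and $A$ be as in \S\ref{models}.
\begin{enumerate}
\item Every finitely generated ideal of $O$ containing a power of $\pi$ is invertible.
\item The ring $A$ is henselian local, and $O$ is the preimage of a henselian valuation ring $V$ of its residue field $K$. If $\xi$ lies over $D$ then $\mathfrak m_A=\bigcap_m\pi^mO$.
\item If $B$ is a local ring integral over $A$, then the integral closure $B^+$ of $O$ in $B$ is the preimage of a valuation ring of the residue field of $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ring $O$ is a direct limit of strict henselizations along local maps. So it is strictly henselian, and $\pi$ is not a zero divisor in it. If $\pi$ is a unit, everything holds with $V=K$. Assume it is not.

(1) The ideal comes from an ideal containing a power of $\pi$ on a neighborhood $Y\to X'$. Apply (F) over $X'$ to the blow-up of $Y$ along this ideal. We get a blow-up $X''$ over which the strict transform is flat. The strict transform is then flat over the \'etale $X''$-space $Y\times_{X'}X''$. It is also proper over this space and isomorphic to it over $U$, so it equals $Y\times_{X'}X''$ by Lemma \ref{flatmono}. Thus the ideal is invertible on $Y\times_{X'}X''$, and hence in $O$.

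(2) Let $J=\bigcap_m\pi^mO$. Then $\pi J=J$, so $J$ is an ideal of $A$. If $x\in O$ and $x\notin\pi^mO$, then the invertible ideal $(x,\pi^m)$ of the local ring $O$ is generated by $x$, so $x$ divides $\pi^m$. Hence $A$ is local with maximal ideal $J$. By (1), of any two elements of $O-J$ one divides the other. So $V=O/J$ is a valuation ring of $K=A/J$, and it is henselian as a quotient of $O$. The pair $(O,J)$ is henselian, and this property depends only on the non-unital ring $J$ \cite[Tag 09XI]{sp}. So $A$ is henselian.

(3) If $x\in J$ and $y\in B$, then $xy=(\pi^{-m}x)(\pi^my)$ is integral over $O$, by taking $m$ large. Hence the radical $\mathfrak m_B$ of $JB$ lies in $B^+$. It follows that $B^+$ is the preimage of the integral closure of $V$ in the algebraic extension $B/\mathfrak m_B$ of $K$. That integral closure is a valuation ring because $V$ is henselian.
\end{proof}

\subsection{The valuative criterion without inseparable extensions}

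\begin{lemma}\label{valuative}
Let $B$ be a strictly henselian local ring with residue field $K$, and let $B^+$ be the preimage of a valuation ring $V$ of $K$. Let $\ov V$ be the extension of $V$ to the algebraic closure $\ov K$. Let $\cM$ be a higher Artin stack locally of finite presentation over $B^+$ with $\cM(\ov V)\simeq\cM(\ov K)$. Then $\cM(B^+)\simeq\cM(B)$.
\end{lemma}

\begin{proof}
We may assume $V\ne K$. For $x,y\in\cM(B^+)$, the stack $\Isom(x,y)$ satisfies the same hypothesis, and its truncation level is lower by one. By induction it suffices to show that every $x\in\cM(B)$ comes from $\cM(B^+)$.

First note that $K$ is dense in $\ov K$ for the valuation topology. Indeed, suppose $K$ has characteristic $p$, and let $a\in K$ and $q>1$ a power of $p$. For $\epsilon\in K^\times$ the roots of the separable polynomial $z^q-\epsilon z-a$ lie in $K$, and they tend to $a^{1/q}$ as $\epsilon\to0$. It follows that $P'(K)$ is dense in $P'(\ov K)$ for every smooth $K$-scheme $P'$. To see this, use local \'etale maps to affine space. They are local homeomorphisms on $\ov K$-points \cite[\S3.1]{ggmb}, and points above $K$-points are $K$-rational.

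Now let $x\in\cM(B)$. Its image in $\cM(\ov K)$ extends to $\ov V$. As $\ov V$ is strictly henselian, the extension lifts to a smooth chart $P\to\cM$, with $P$ affine of finite presentation over $B^+$. The stack $P\times_{\cM}\Spec B$ is smooth over $B$ and acquires a $\ov K$-point. Lift this point to a smooth affine chart $P'$ of that stack. Then $P'$ is a smooth $B$-scheme mapping to $P$.

The preimage of $P(\ov V)$ in $P'(\ov K)$ is open and non-empty, so it contains a $K$-point. By Hensel's lemma this $K$-point lifts to $P'(B)$. Its image in $P(B)$ lies over $x$ and reduces to a point of $P(V)$. Since $P$ is affine, this image lies in $P(B^+)$.
\end{proof}

\end{document}
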